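\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cube}{\mathbb{B}^n}
\newcommand{\PSD}[1]{\mathcal{S}_+^{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title[Strong ETH for semidefinite relaxations]{The strong exponential time hypothesis holds for semidefinite relaxations of binary polynomial optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how large a semidefinite relaxation must be in order to approximate the minimum of a low-degree polynomial on the boolean cube $\{0,1\}^n$. Listing all points gives an exact relaxation of size $2^n$. By a result of Slot and Laurent, the sum-of-squares hierarchy reaches any fixed accuracy for any fixed degree with size $2^{(1-\eps)n}$, for some $\eps>0$. We prove that no semidefinite relaxation can do this with $\eps$ independent of the degree. More precisely, for every $\eps>0$ there is a $k=O(\eps^{-8})$ such that relaxations of size $2^{(1-\eps)n}$ cannot distinguish satisfiable systems of $k$-ary constraints from systems in which every assignment violates almost half of the constraints. The analogous statement holds for Max-$k$-SAT. This is an unconditional gap version of the strong exponential time hypothesis for linear and semidefinite relaxations. The proof combines a dimension-free concentration inequality for matrix square roots, a lifting theorem with asymptotically optimal exponent, and a list-decoding argument.
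\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a real polynomial of degree $d$ in $n$ variables, and let $\cube=\{0,1\}^n$. We are concerned with lower bounds on
\begin{equation}\label{eq:problem}
f_{\min}:=\min_{x\in\cube}f(x).
\end{equation}
Constraint satisfaction provides the main examples. Given a list of boolean constraints, each on $k$ variables, the fraction of constraints violated by $x$ is a polynomial of degree at most $k$. Thus \eqref{eq:problem} contains \textsc{max-cut} and \textsc{max-$k$-sat}.

One can solve \eqref{eq:problem} by inspecting $2^n$ points. The \emph{strong exponential time hypothesis} (SETH) of Impagliazzo and Paturi \cite{IP} predicts that, already for $k$-\textsc{sat}, no algorithm improves the base $2$ by an amount independent of $k$. The purpose of this paper is to prove this prediction for semidefinite relaxations, even when only a very coarse approximation is asked for.

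\subsection{The sum-of-squares hierarchy and general relaxations}
Write $\PSD{N}$ for the cone of real positive semidefinite $N\times N$ matrices, and $\langle A,B\rangle=\Tr(AB)$. A \emph{relaxation of size $N$} is an arbitrary map $A:\cube\to\PSD{N}$. It gives the lower bound
\begin{equation}\label{eq:fA}
f_A:=\sup\big\{\lambda:\ \exists B\in\PSD{N}\text{ with } f(x)-\lambda=\langle A(x),B\rangle\ \ \forall x\in\cube\big\}\le f_{\min},
\end{equation}
where $\sup\emptyset=-\infty$. Diagonal maps $A$ correspond to linear programs. If $A(x)=v(x)v(x)^\top$, with $v(x)$ the vector of multilinear monomials of degree at most $r$, then $f_A$ is the level-$r$ bound $f_{(r)}$ of the sum-of-squares hierarchy \cite{Las,Par}.

Definition \eqref{eq:fA} covers the usual model of semidefinite extended formulations \cite{GPT,LRS}. In that model one fixes an affine section $Q$ of $\PSD{N}$ and points $A(x)\in Q$. Each instance $f$ is encoded by an affine function $\ell_f$ with $\ell_f(A(x))=f(x)$, and the bound is $\lambda=\inf_Q\ell_f$. Slater's condition holds after passing to the smallest face of $\PSD{N}$ containing $Q$. So if $\lambda$ is finite, duality gives $B\succeq0$ with $\ell_f-\lambda=\langle\cdot,B\rangle$ on $Q$, and hence $\lambda\le f_A$. No symmetry, sparsity or computability is required of $A$.

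The hierarchy is exact when $2r\ge n+d-1$ \cite{FSP,STKI}. Slot and Laurent \cite{SL} analyzed the levels below this threshold. They showed that, for fixed $d$ and $r/n\to\rho$ with $\rho<1/2$ close enough to $1/2$,
\begin{equation}\label{eq:SL}
\frac{f_{\min}-f_{(r)}}{\|f\|_\infty}\le 2C_d\Big(\frac12-\sqrt{\rho(1-\rho)}\Big)+o(1).
\end{equation}
Here $\|f\|_\infty=\max_{\cube}|f|$, and $C_d$ depends only on $d$. The size of this level is $2^{(h(\rho)+o(1))n}$, where $h$ is the binary entropy function. So for each degree and each accuracy, size $2^{(1-\eps)n}$ suffices for some $\eps>0$. However, the saving $\eps$ tends to $0$ as $d$ grows. One may ask whether a sharper analysis, or an entirely different relaxation, could keep it bounded away from $0$. Our first result shows that this is impossible, even if we tolerate a very large relative error.

\begin{theorem}\label{thm:poly}
For every $M\ge1$ there is a constant $C(M)$ with the following property. Let $0<\eps<1$, let $d\ge C(M)\,\eps^{-8}$, and let $n$ be large enough. Then for every relaxation $A$ of size at most $2^{(1-\eps)n}$ there is a polynomial $f$ of degree at most $d$ with
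\[
\frac{f_{\min}-f_A}{\|f\|_\infty}\ge M.
\]
\end{theorem}

By \eqref{eq:SL}, the degree in Theorem \ref{thm:poly} has to grow as $\eps\to0$.

\subsection{Constraint satisfaction}
Theorem \ref{thm:poly} follows from a more precise statement, which is our main result. The \emph{scope} of a constraint is the set of variables on which it is defined. A constraint is \emph{balanced} if exactly half of the assignments satisfy it.

\begin{theorem}\label{thm:main}
For every $0<\eta<1/2$ there is a constant $C'(\eta)$ with the following property. For every $0<\eps<1$ there are $k\le C'(\eta)\,\eps^{-8}$ and $\sigma>0$ such that, for all large $n$, there is a probability distribution on systems of $O_\eta(n)$ balanced constraints with scopes of size $k$, satisfying the following. Let $f(x)$ denote the fraction of constraints violated by $x\in\cube$.
\begin{enumerate}
\item[(i)] All systems in the support have the same scopes, and they satisfy $|f(x)-1/2|\le\eta$ for all $x\in\cube$.
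\item[(ii)] For every relaxation $A$ of size at most $2^{(1-\eps)n}$, we have $f_A\le2^{-\sigma n}$ with probability at least $1-2^{-n}$.
\end{enumerate}
\end{theorem}

So no assignment is noticeably better than a random one, and yet the bound $f_A$ is smaller than the weight of a single constraint. Since the scopes are fixed, this remains true for relaxations designed for the sparsity pattern of the instance.

\begin{corollary}\label{cor:sat}
For all $\eps,\eta\in(0,1)$ there are $k=O_\eta(\eps^{-8})$ and $\sigma>0$ such that the following holds for all large $n$. For every relaxation $A$ of size at most $2^{(1-\eps)n}$ there is a $k$-CNF formula with $O_{\eps,\eta}(n)$ clauses, whose fraction $f$ of violated clauses satisfies
\[
f_{\min}\ge(1-\eta)\,2^{-k}\qquad\text{and}\qquad f_A\le2^{-\sigma n}.
\]
\end{corollary}

The gap in Corollary \ref{cor:sat} is essentially the largest possible, since a random assignment violates a fraction $2^{-k}$ of the clauses. The exponent is also best possible, since there is an exact linear relaxation of size $2^n$.

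\subsection{Related work}
Grigoriev \cite{Gri} and Schoenebeck \cite{Sch} proved that the sum-of-squares hierarchy needs $\delta n$ levels to refute random parity constraints, for a small constant $\delta>0$. We use their theorem as a black box.

For general relaxations, the first lower bounds concerned exact linear formulations. The cut polytope needs size $2^{\Omega(n)}$ \cite{FMPTW}, and $1.5^{n-O(1)}$ was shown in \cite{KW}. For approximating constraint satisfaction problems by linear programs, quasi-polynomial bounds were obtained in \cite{CLRS} and bounds $2^{n^{\Omega(1)}}$ in \cite{KMR}. Lee, Raghavendra and Steurer \cite{LRS} treated semidefinite programs. They obtained a quasi-polynomial bound for approximating \textsc{max-3-sat}, and $2^{\Omega(n^{2/13})}$ for the cut polytope.

Two recent papers are the closest to ours. A preprint of OpenAI \cite{OAI} proves that semidefinite lifts of the perfect matching polytope have size $2^{\Omega(n)}$. Kothari and Lin \cite{KL} prove exponential lower bounds on semidefinite relaxations for constraint satisfaction problems. Bounds of the form $2^{\Omega(n)}$ are the counterpart of the ordinary exponential time hypothesis. To our knowledge, no lower bound for approximation with an exponent arbitrarily close to $n$ was known, even for linear programs.

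We take from \cite{OAI} the scheme of averaging one block of variables at a time while controlling a weighted Gram matrix of Fourier coefficients. The potential used there is a squared Frobenius norm, which is controlled by a variance estimate. In our setting such an estimate gives no information once the size exceeds $2^{n/2}$. We replace it by Lemma \ref{lem:sqrt} below.

Unconditional forms of SETH are known for some restricted proof systems, such as regular resolution \cite{BI,BT}. Replacing variables by parities, as we do in Section \ref{sec:base}, is a standard device in that area.

\subsection{Overview of the proof}
We split the $n$ variables into $m$ blocks of constant size. A block consists of a pointer with $W$ possible values and a few further bits. A random table, which is part of the instance, turns the $i$-th block into a short output $y_i$. The instance is $f(x)=g(y_1,\dots,y_m)$ for a fixed function $g$. The argument has three steps.
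\begin{enumerate}
\item We prove that the square root of a sum of independent positive semidefinite matrices fluctuates only about as much as the square root of a single summand (Lemma \ref{lem:sqrt}).
\item We use this to turn a certificate of size $N$ for $f-\lambda$ into an identity $g-\lambda=\|P\|^2$. The Fourier coefficients of $P$ that involve $j$ blocks have squared norm at most about $N\,W^{-j}$ (Theorem \ref{thm:lift}). If $N\le2^{(1-\eps)n}$, then $P$ is exponentially close to a function of degree $(1-\Omega(\eps))m$.
\item We construct $g$ so that squares of this very high degree cannot certify any noticeable positive bound (Proposition \ref{prop:base}).
\end{enumerate}
Step 2 cannot give a much smaller degree, because a relaxation of size $2^{(1-\eps)n}$ can list all assignments to a fraction $1-\eps$ of the blocks. For Step 3 we start from a system that is hard for degree $\delta m$, and we spread each of its variables over many blocks. In terms of the original variables, the Fourier support of $P$ then breaks up into a bounded number of small clusters.

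\subsection*{Organization}
Section \ref{sec:prelim} fixes notation and recalls the theorem of Grigoriev and Schoenebeck. Steps 2 and 3 are carried out in Sections \ref{sec:lift} and \ref{sec:base}. We combine them in Section \ref{sec:proof}. The proof of Lemma \ref{lem:sqrt} is given in Section \ref{sec:sqrt}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Some notation}
Finite sets carry the uniform probability measure unless stated otherwise. Logarithms are in base $2$. For a real matrix $Z$, the Schatten norm $\|Z\|_p$ is the $\ell_p$-norm of its singular values, and $\|Z\|_{\rm op}$ is the largest singular value. We have
\[
\|Z^\top Z\|_p=\|ZZ^\top\|_p=\|Z\|_{2p}^2 .
\]
If $0\preceq Z\preceq Z'$, then $\|Z\|_p\le\|Z'\|_p$ and $\|Z\|_{\rm op}\le\|Z\|_p\le\Tr Z$.

\subsection*{Fourier analysis in blocks}
Let $Y=\F_2^a$. The characters of $Y^m$ are $\chi_\alpha(y)=(-1)^{\alpha\cdot y}$ for $\alpha\in Y^m$. We set
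\[
\supp\alpha=\{i\in[m]:\alpha_i\ne0\},\qquad|\alpha|=|\supp\alpha|.
\]
Then $|\alpha+\alpha'|$ is a metric on $Y^m$. A function $P$ from $Y^m$ to a Euclidean space has an expansion $P=\sum_\alpha\widehat P(\alpha)\chi_\alpha$, and $\E\|P\|^2=\sum_\alpha\|\widehat P(\alpha)\|^2$. Its \emph{degree} is the largest $|\alpha|$ with $\widehat P(\alpha)\ne0$. If $R$ takes values in the symmetric matrices, then orthogonality of characters also gives
\begin{equation}\label{eq:parseval}
\E_y\,R(y)^2=\sum_\alpha\widehat R(\alpha)^2 .
\end{equation}

\subsection*{Parity constraints}
For $z\in\{\pm1\}^m$ and $S\subseteq[m]$, write $z^S=\prod_{j\in S}z_j$.

\begin{theorem}[\cite{Gri,Sch}]\label{thm:GS}
For every $\eta>0$ there is a $\delta\in(0,1)$ such that the following holds for all large $m$. There are a system of $\lceil m/\eta^2\rceil$ equations $z^S=\pm1$ with $|S|=3$, and a linear functional $L_0$ on the real functions on $\{\pm1\}^m$, such that:
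\begin{enumerate}
\item[(i)] the fraction $g_0(z)$ of violated equations satisfies $|g_0(z)-1/2|\le\eta$ for all $z$;
\item[(ii)] $L_0(1)=1$, $L_0(g_0)=0$, and $L_0(q^2)\ge0$ whenever $\deg q\le\delta m$;
\item[(iii)] $|L_0(z^S)|\le1$ for all $S\subseteq[m]$.
\end{enumerate}
\end{theorem}

A random system has these properties with high probability. Item (i) follows from Hoeffding's inequality and a union bound, and item (ii) is the cited result. Item (iii) follows from (ii) by Cauchy--Schwarz when $|S|\le2\lfloor\delta m\rfloor$. For larger $S$ we set $L_0(z^S)=0$.

\section{From small relaxations to sums of squares}\label{sec:lift}

The following inequality is the analytic core of the paper. It involves neither the size of the matrices nor the number of summands.

\begin{lemma}\label{lem:sqrt}
For every integer $p\ge1$ there is a constant $\kappa_p$, with $1\le\kappa_p=O(p^6)$, such that the following holds. Let $Z_1,\dots,Z_W$ be independent random positive semidefinite matrices, each taking finitely many values, and let $S=\sum_jZ_j$. Then
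\[
\E\big\|S^{1/2}-\E S^{1/2}\big\|_{2p}^{2p}\le\kappa_p^{\,p}\sum_{j=1}^W\E\|Z_j\|_p^p .
\]
\end{lemma}

Fix positive integers $a,p,W$ and set
\begin{equation}\label{eq:theta}
Y=\F_2^a,\qquad X=[W]\times Y,\qquad\theta=\kappa_p\,W^{-1+1/p}.
\end{equation}
A \emph{table} is a map $c:[W]\to Y$. It defines
\[
\phi_c:X\to Y,\qquad\phi_c(\omega,v)=v+c(\omega).
\]
Every fibre of $\phi_c$ has exactly $W$ elements. For a tuple of tables $c=(c_1,\dots,c_m)$, we also write $\phi_c:X^m\to Y^m$ for the map that applies $\phi_{c_i}$ to the $i$-th block. Random tables always have independent uniform entries.

\begin{theorem}\label{thm:lift}
Let $A:X^m\to\PSD{N}$. There are numbers $\Gamma_c\ge0$, indexed by the $m$-tuples of tables, which satisfy
\[
\E_c\,\Gamma_c^{\,p}\le(2^mN)^p
\]
and have the following property. Suppose that $g:Y^m\to[0,1]$ and $B\in\PSD{N}$ satisfy $g(\phi_c(x))=\langle A(x),B\rangle$ for all $x\in X^m$. Then $g=\|P\|^2$ for a function $P$ from $Y^m$ to a Euclidean space with
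\begin{equation}\label{eq:decay}
\|\widehat P(\alpha)\|^2\le\Gamma_c\,\theta^{|\alpha|}\qquad(\alpha\in Y^m).
\end{equation}
\end{theorem}

\subsection*{Averaging over one block}
For $y\in Y$, let $e(y)\in\R^Y$ be the column vector with entries
\[
e(y)_0=1,\qquad e(y)_\alpha=\theta^{1/2}\chi_\alpha(y)\quad(\alpha\ne0).
\]

\begin{lemma}\label{lem:block}
Let $G:X\to\PSD{N}$. For each table $c$ there is a matrix $G'_c\in\PSD{|Y|N}$ such that
\begin{equation}\label{eq:block1}
(e(y)\otimes I)^\top\,G'_c\,(e(y)\otimes I)=\E\big[G(x)\mid\phi_c(x)=y\big]\qquad(y\in Y),
\end{equation}
and these matrices satisfy
\begin{equation}\label{eq:block2}
\E_c\|G'_c\|_p^p\le2^p\,\E_x\|G(x)\|_p^p .
\end{equation}
\end{lemma}

\begin{proof}
The right-hand side of \eqref{eq:block1} is
\[
S_c(y)=\frac1W\sum_{\omega\in[W]}G\big(\omega,\,y+c(\omega)\big).
\]
Put $R_c(y)=S_c(y)^{1/2}$. Let $T_c$ be the block row matrix with blocks $\widehat R_c(0)$ and $\theta^{-1/2}\widehat R_c(\alpha)$ for $\alpha\ne0$, and set $G'_c=T_c^\top T_c$. Then $T_c(e(y)\otimes I)=R_c(y)$, which gives \eqref{eq:block1}.

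The law of $S_c(y)$ under a random table does not depend on $y$. Hence neither does $\bar R:=\E_cR_c(y)$. Applying \eqref{eq:parseval} to $R_c$ and to $R_c-\bar R$ gives
\[
\widehat R_c(0)^2\preceq\E_yS_c(y)=\E_xG(x),\qquad
\sum_{\alpha\ne0}\widehat R_c(\alpha)^2\preceq\E_y\big(R_c(y)-\bar R\big)^2 .
\]
Since $T_cT_c^\top=\widehat R_c(0)^2+\theta^{-1}\sum_{\alpha\ne0}\widehat R_c(\alpha)^2$, we obtain
\begin{equation}\label{eq:block3}
\|G'_c\|_p\le\|\E_xG(x)\|_p+\theta^{-1}\,\E_y\|R_c(y)-\bar R\|_{2p}^2 .
\end{equation}

Let $\nu=(\E_x\|G(x)\|_p^p)^{1/p}$. The first term in \eqref{eq:block3} is at most $\nu$. For fixed $y$, the summands $Z_\omega=G(\omega,y+c(\omega))/W$ of $S_c(y)$ are independent, and $\sum_\omega\E_c\|Z_\omega\|_p^p=W^{1-p}\nu^p$. Lemma \ref{lem:sqrt} therefore gives
\[
\big(\E_c\|R_c(y)-\bar R\|_{2p}^{2p}\big)^{1/p}\le\kappa_pW^{-1+1/p}\,\nu=\theta\nu .
\]
Taking $L^p$-norms over $c$ in \eqref{eq:block3} and using Minkowski's inequality, we get $(\E_c\|G'_c\|_p^p)^{1/p}\le2\nu$.
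\end{proof}

\subsection*{Averaging over all blocks}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
We first normalize $A$ by the argument of Kiefer and Wolfowitz \cite{KiW}; see \cite{BDP} for a related rescaling. The case $A=0$ is trivial. Otherwise, by restricting to the span of the ranges of the matrices $A(x)$, we may assume that $\sum_xA(x)\succ0$.

Choose a probability measure $\mu$ on $X^m$ that maximizes the determinant of $\Sigma=\sum_x\mu(x)A(x)$. Replacing $A(x)$ by $\Sigma^{-1/2}A(x)\Sigma^{-1/2}$ does not change the set of functions $\langle A(\cdot),B\rangle$ with $B\succeq0$. So we may assume that $\Sigma=I$. The derivative of $\log\det((1-s)I+sA(x))$ at $s=0$ is then nonpositive, which means that
\begin{equation}\label{eq:trace}
\Tr A(x)\le N\qquad(x\in X^m).
\end{equation}
Moreover, any $B$ as in the statement satisfies $\Tr B=\sum_x\mu(x)\,g(\phi_c(x))\le1$.

We now define matrices $G_i\in\PSD{|Y|^iN}$, which depend on $c_1,\dots,c_i$ and on $x_{i+1},\dots,x_m$. Let $G_0=A$. Given $G_{i-1}$, fix $c_1,\dots,c_{i-1}$ and $x_{i+1},\dots,x_m$, and apply Lemma \ref{lem:block} to the map $x_i\mapsto G_{i-1}$. Let $G_i$ be the matrix that the lemma assigns to the table $c_i$.

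Write $\mathbf e_i=e(y_i)\otimes\dots\otimes e(y_1)\otimes I_N$. By \eqref{eq:block1} and induction on $i$,
\begin{equation}\label{eq:invariant}
\mathbf e_i^\top G_i\,\mathbf e_i=\E_{x_1,\dots,x_i}\big[A(x)\mid\phi_{c_j}(x_j)=y_j\text{ for }j\le i\big].
\end{equation}
By \eqref{eq:block2}, the average of $\|G_i\|_p^p$ over all tables and all remaining blocks grows by a factor of at most $2^p$ in each step. By \eqref{eq:trace}, it starts at a value of at most $N^p$. So $\Gamma_c:=\|G_m\|_p$ satisfies $\E_c\Gamma_c^{\,p}\le(2^mN)^p$.

Split $G_m^{1/2}$ into blocks $T_\alpha$ of $N$ columns each, indexed by $\alpha\in Y^m$. Then $\|T_\alpha\|_{\rm op}^2\le\Gamma_c$, and
\[
G_m^{1/2}\,\mathbf e_m=\sum_\alpha\theta^{|\alpha|/2}\chi_\alpha(y)\,T_\alpha .
\]
Let $P(y)=G_m^{1/2}\mathbf e_mB^{1/2}$, which we measure in the Frobenius norm. Taking the inner product of \eqref{eq:invariant} for $i=m$ with $B$ gives $\|P(y)\|^2=g(y)$. Finally,
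\[
\|\widehat P(\alpha)\|^2=\theta^{|\alpha|}\|T_\alpha B^{1/2}\|_2^2\le\theta^{|\alpha|}\,\Gamma_c\Tr B\le\theta^{|\alpha|}\,\Gamma_c .\qedhere
\]
\end{proof}

\section{A system that resists squares of nearly full degree}\label{sec:base}

In this section we raise the degree $\delta m$ in Theorem \ref{thm:GS} to almost $m$. The price is a larger alphabet, a larger arity and an exponentially small error.

\begin{proposition}\label{prop:base}
Let $\eta>0$ and let $t\ge3$ be an integer. There are $\tau>0$ and an integer $\Delta=O_\eta(t^3\log t)$ such that the following holds for $Y=\F_2^{3\Delta}$ and all large $m$. There are a system of $\lceil m/\eta^2\rceil$ balanced constraints on $Y^m$, each depending on at most $3\Delta$ blocks, and a linear functional $L$ on the real functions on $Y^m$, such that:
\begin{enumerate}
\item[(i)] the fraction $g(y)$ of violated constraints satisfies $|g(y)-1/2|\le\eta$ for all $y$;
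\item[(ii)] $L(1)=1$ and $L(g)=0$;
\item[(iii)] $|L(\psi)|\le8^m\,\E|\psi|$ for every function $\psi$;
\item[(iv)] every vector-valued function $P$ of degree at most $(1-2/t)m$ satisfies
\[
L\big(\|P\|^2\big)\ge-t\,2^{-\tau m/2}\,\E\|P\|^2 .
\]
\end{enumerate}
\end{proposition}

Let $\delta$, $g_0$ and $L_0$ be as in Theorem \ref{thm:GS}. We set $\tau=\delta/(3t)$ and choose $\beta>0$ with
\begin{equation}\label{eq:beta}
h(\beta)+3\beta\le\tau/2 .
\end{equation}
We may take $\beta=c_0\tau/\log(1/\tau)$ for a small absolute constant $c_0>0$. Note that $\beta\le\tau$. Finally, we set $\Delta=\lceil2t^2/\beta\rceil$, so that $\Delta=O_\eta(t^3\log t)$.

\subsection*{Making the moments decay}
Let $U=(\F_2^3)^m$. For $u_j\in\F_2^3$, let $\maj(u_j)\in\{\pm1\}$ be the majority of the three signs $(-1)^{u_{j,1}},(-1)^{u_{j,2}},(-1)^{u_{j,3}}$. This function has mean zero, and its Fourier coefficients lie in $\{0,\pm1/2\}$. For $u\in U$, put $z(u)=(\maj(u_j))_{j\in[m]}$. Define a functional on the functions on $U$, and its moments, by
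\[
L_1(\psi)=L_0\Big(z\mapsto\E\big[\psi(u)\mid z(u)=z\big]\Big),\qquad\ell(I)=L_1(\chi_I)\quad(I\in U).
\]
Then $L_1(1)=1$, and $L_1$ vanishes on the function $u\mapsto g_0(z(u))$.

\begin{lemma}\label{lem:maj}
We have $|\ell(I)|\le2^{-|I|}$ for all $I\in U$. The matrix $(\ell(I+J))$, indexed by the $I,J\in U$ with $|I|,|J|\le\delta m$, is positive semidefinite.
\end{lemma}

\begin{proof}
Given $z(u)=z$, the blocks $u_j$ are independent, with densities $1+z_j\maj(u_j)$. Hence
\[
\ell(I)=L_0\big(z^{\supp I}\big)\prod_{j\in\supp I}\widehat{\maj}(I_j),
\]
and the first claim follows from Theorem \ref{thm:GS}(iii).

For the second claim, let $u'$ be uniform among the points with $z(u')=(1,\dots,1)$. Let $z*u'$ be obtained from $u'$ by flipping all three bits of each block $j$ with $z_j=-1$. Then $z*u'$ is uniform among the points $u$ with $z(u)=z$. If $q$ is a function on $U$ of degree at most $\delta m$, then so is $z\mapsto q(z*u')$ for each $u'$. Therefore $L_1(q^2)=\E_{u'}L_0\big(q(z*u')^2\big)\ge0$.
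\end{proof}

\subsection*{Spreading the variables}
We use the distance amplification of Alon, Bruck, Naor, Naor and Roth \cite{ABNNR}. We claim that there are permutations $\pi_1,\dots,\pi_\Delta$ of $[m]$ such that, for all $S,Z\subseteq[m]$,
\begin{equation}\label{eq:disperser}
|S|\ge\beta m\ \text{ and }\ |Z|\ge m/t^2\quad\Longrightarrow\quad\pi_s(Z)\cap S\ne\emptyset\ \text{ for some }s.
\end{equation}
Indeed, a random permutation maps $Z$ into the complement of $S$ with probability at most $(1-\beta)^{|Z|}\le e^{-\beta m/t^2}$. So $\Delta$ independent permutations violate \eqref{eq:disperser} with probability at most $4^me^{-2m}<1$.

Write $y\in Y^m$ as $(y_{i,s})$, with $i\in[m]$, $s\in[\Delta]$ and $y_{i,s}\in\F_2^3$. Define linear maps $u:Y^m\to U$ and $\iota:U\to Y^m$ by
\[
u(y)_j=\sum_{s=1}^\Delta y_{\pi_s^{-1}(j),\,s},\qquad\iota(I)_{i,s}=I_{\pi_s(i)} .
\]
The map $u$ is surjective, $\iota$ is injective, and $\chi_I(u(y))=\chi_{\iota(I)}(y)$.

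The next lemma is a list-decoding statement for the code $\iota(U)$, in the spirit of \cite{GI}.

\begin{lemma}\label{lem:list}
Let $\alpha\in Y^m$ and $\mathcal I=\{I\in U:|\alpha+\iota(I)|\le(1-2/t)m\}$. Then $|\mathcal I|\le t\,2^{\tau m/2}$. Moreover, $\mathcal I$ can be partitioned into classes of diameter at most $\delta m$, such that elements of different classes are at distance more than $\tau m$.
\end{lemma}

\begin{proof}
For $I\in\mathcal I$, let $Z_I$ be the set of blocks on which $\alpha+\iota(I)$ vanishes. Then $|Z_I|\ge2m/t$. If $i\in Z_I\cap Z_J$, then $\iota(I+J)_i=0$, so no $\pi_s(i)$ lies in $\supp(I+J)$. By \eqref{eq:disperser}, $|I+J|\ge\beta m$ thus implies $|Z_I\cap Z_J|<m/t^2$.

If $\mathcal I$ contained $t$ elements at pairwise distance at least $\beta m$, the union of their sets $Z_I$ would have size at least $2m-\binom t2m/t^2>m$. This is impossible. Hence there are fewer than $t$ \emph{centres} such that each element of $\mathcal I$ is within distance $\beta m$ of a centre. By \eqref{eq:beta},
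\[
|\mathcal I|\le t\sum_{j\le\beta m}\binom mj7^j\le t\,2^{(h(\beta)+3\beta)m}\le t\,2^{\tau m/2}.
\]

Join two elements of $\mathcal I$ if their distance is at most $\tau m$, and take the connected components as classes. Assign to each element a centre within distance $\beta m$. Along a path, consecutive centres are at distance at most $(\tau+2\beta)m\le3\tau m$. After loops are removed, the sequence of centres has at most $t-2$ steps. So the endpoints of the path are at distance at most $3(t-2)\tau m+2\beta m\le\delta m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Substitute $z=z(u(y))$ in the equations of Theorem \ref{thm:GS}, so that $g(y)=g_0(z(u(y)))$. Each $z_j$ depends on at most $\Delta$ blocks of $y$, and $z$ is uniform when $y$ is. So the constraints are balanced, each depends on at most $3\Delta$ blocks, and (i) holds.

Define
\[
L(\psi)=\sum_{I\in U}\ell(I)\,\widehat\psi(\iota(I)).
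\]
For a function $\psi_1$ on $U$ we have $L(\psi_1\circ u)=L_1(\psi_1)$, which gives (ii). Item (iii) holds because $|U|=8^m$, $|\ell(I)|\le1$ and $|\widehat\psi(\alpha)|\le\E|\psi|$.

For (iv), we expand
\[
L(\|P\|^2)=\sum_{\alpha,\alpha'}L(\chi_{\alpha+\alpha'})\,\big\langle\widehat P(\alpha),\widehat P(\alpha')\big\rangle ,
\]
where $\alpha,\alpha'$ range over the frequencies of weight at most $(1-2/t)m$. The coefficient $L(\chi_{\alpha+\alpha'})$ vanishes unless $\alpha$ and $\alpha'$ lie in the same coset of $\iota(U)$. On one coset, the matrix of coefficients is $\Lambda=(\ell(I+J))_{I,J\in\mathcal I}$, with $\mathcal I$ as in Lemma \ref{lem:list}. By Parseval's identity, it suffices to show that $\Lambda\succeq-t\,2^{-\tau m/2}I$.

Write $\Lambda=\Lambda'+\Lambda''$, where $\Lambda'$ keeps the entries for which $I$ and $J$ lie in the same class. Fix a class and an element $I_0$ of it. Translation by $I_0$ preserves the sums $I+J$ and moves the class into $\{I:|I|\le\delta m\}$. So $\Lambda'\succeq0$ by Lemma \ref{lem:maj}. By the same lemma, all entries of $\Lambda''$ are at most $2^{-\tau m}$ in absolute value. Hence $\|\Lambda''\|_{\rm op}\le|\mathcal I|\,2^{-\tau m}\le t\,2^{-\tau m/2}$.
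\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection*{The instances}
Let $t=\lceil8/\eps\rceil$, and let $\tau$ and $\Delta$ be given by Proposition \ref{prop:base}. We use \eqref{eq:theta} with
\[
p=t,\qquad a=3\Delta,\qquad W=2^w,\qquad w=t\,\big(2\Delta+3+\lceil\log\kappa_t\rceil\big).
\]
Then $\theta\le1$. We identify $X=[W]\times Y$ with $\{0,1\}^K$, where $K=w+3\Delta$. Set
\[
k=3\Delta K=O_\eta(t^7\log^2t)=O_\eta(\eps^{-8}).
\]

Let $m=\lfloor n/K\rfloor$, and group $Km$ of the variables into $m$ blocks, so that they range over $X^m$. Take the system of Proposition \ref{prop:base}, choose random tables $c=(c_1,\dots,c_m)$, and substitute $y=\phi_c(x)$. The fraction of violated constraints is then $f=g\circ\phi_c$.

Each constraint depends on a set of at most $k$ variables that does not vary with $c$. We enlarge this set to a scope of size exactly $k$. The constraints are still balanced, because $\phi_c$ maps the uniform measure to the uniform measure. This proves item (i) of Theorem \ref{thm:main}.

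\subsection*{Bounding the relaxation}
Let $A$ be a relaxation of size $N\le2^{(1-\eps)n}$. We restrict it to $X^m$ by setting the unused variables to zero, and apply Theorem \ref{thm:lift}. By Markov's inequality, with probability at least $1-2^{-n}$ we have
\begin{equation}\label{eq:Gamma}
\Gamma_c\le2^{n/t}\,2^mN\le2^m\,2^{(1-7/t)n}\le2^{K+m+(1-7/t)Km}.
\end{equation}
Here we used $\eps\ge8/t$ and $n\le K(m+1)$. Fix tables $c$ that satisfy \eqref{eq:Gamma}.

Suppose that $f-\lambda=\langle A(\cdot),B\rangle$ with $B\succeq0$ and $\lambda\ge0$. Since $\phi_c$ is surjective, $g-\lambda$ takes values in $[0,1]$. By Theorem \ref{thm:lift}, we can write $g-\lambda=\|P\|^2$, where $P$ satisfies \eqref{eq:decay}. Split $P=P_{\rm lo}+P_{\rm hi}$, where $P_{\rm lo}$ contains the frequencies with $|\alpha|\le(1-2/t)m$. Note that $\E\|P_{\rm lo}\|^2\le\E\|P\|^2\le1$.

There are $2^{3\Delta m}$ frequencies in total, and
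\[
(1-2/t)\log\theta\le\log\kappa_t-(1-3/t)w .
\]
So \eqref{eq:decay} and \eqref{eq:Gamma} give $\E\|P_{\rm hi}\|^2\le2^{K+bm}$, where
\begin{align*}
b&=3\Delta+1+(1-7/t)(w+3\Delta)+\log\kappa_t-(1-3/t)w\\
&\le6\Delta+1+\log\kappa_t-4w/t\ \le\ -8 .
\end{align*}
By Cauchy--Schwarz,
\[
\E\,\big|\|P\|^2-\|P_{\rm lo}\|^2\big|=\E\,\big|\langle P_{\rm hi},P+P_{\rm lo}\rangle\big|\le2\cdot2^{K/2-4m}.
\]

We now apply $L$ to the identity $g-\lambda=\|P\|^2$. Items (ii), (iii) and (iv) of Proposition \ref{prop:base} yield
\[
-\lambda=L\big(\|P\|^2\big)\ge L\big(\|P_{\rm lo}\|^2\big)-8^m\cdot2^{K/2+1-4m}\ge-t\,2^{-\tau m/2}-2^{K/2+1-m}.
\]
With $\sigma=\tau/(4K)$, it follows that $\lambda\le2^{-\sigma n}$ for all large $n$. Hence $f_A\le2^{-\sigma n}$, which proves item (ii). \qed

\subsection*{Consequences}
We use that $(sf+s')_A=s\,f_A+s'$ for $s>0$ and $s'\in\R$.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
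Apply Theorem \ref{thm:main} with $\eta=1/(8M)$, and pick a system with $f_A\le2^{-\sigma n}$. The polynomial $F=f-1/2$ has degree at most $k$ and satisfies $\|F\|_\infty\le\eta$. For large $n$,
\[
F_{\min}-F_A\ge1/2-\eta-2^{-\sigma n}\ge1/4 .
\]
In particular $F\ne0$, and its relative error is at least $1/(4\eta)\ge M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sat}]
Apply Theorem \ref{thm:main} with $\eta/2$, and pick a system with $f_A\le2^{-\sigma n}$. Replace each constraint by the $2^{k-1}$ clauses that forbid its violating assignments. A point $x$ violates exactly one of these clauses if it violates the constraint, and none otherwise. So the fraction of violated clauses is $2^{1-k}f$, and both bounds follow.
\end{proof}

\section{Proof of Lemma \ref{lem:sqrt}}\label{sec:sqrt}

We use three classical results. Let $q\ge2$, and let $C$ denote an absolute constant. Consider a filtration on a finite probability space, with conditional expectations $\E_0,\dots,\E_W$. For random symmetric matrices $V_1,\dots,V_W$, put
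\[
\mathcal N(V_j)=\Big(\E\big\|[V_1\ \cdots\ V_W]\big\|_q^q\Big)^{1/q}=\Big(\E\Big\|\Big(\sum_jV_j^2\Big)^{1/2}\Big\|_q^q\Big)^{1/q}.
\]
This is a norm on such sequences.
\begin{itemize}
\item \emph{Noncommutative Burkholder--Gundy inequality.} If $(V_j)$ is a martingale difference sequence, then $(\E\|\sum_jV_j\|_q^q)^{1/q}\le Cq\,\mathcal N(V_j)$.
\item \emph{Noncommutative Stein inequality.} For every sequence $(V_j)$, we have $\mathcal N(\E_jV_j)\le Cq\,\mathcal N(V_j)$.
\item \emph{Triangular truncation.} Given real numbers $s_i$ and $s'_l$, the map that sets to zero all entries $(i,l)$ of a matrix with $s_i<s'_l$ has norm at most $Cq$ with respect to $\|\cdot\|_q$.
\end{itemize}
The first two are due to Pisier and Xu \cite[Theorems 2.1 and 2.3]{PX}; see \cite{JX} for the order of the constants. For the third, see \cite{GK}.

The next lemma goes back to Davies \cite{Dav}. We include the short argument in order to track the constant.

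\begin{lemma}\label{lem:schur}
Let $s_i>0$ and $s'_l\ge0$. Entrywise multiplication by $s_i/(s_i+s'_l)$ has norm $O(q)$ with respect to $\|\cdot\|_q$.
\end{lemma}

\begin{proof}
By continuity, we may assume that all $s'_l>0$. With $\zeta(\xi)=1/(1+e^{|\xi|})$, we have
\[
\frac s{s+s'}=1_{s\ge s'}+(1-2\cdot1_{s\ge s'})\,\zeta(\ln s-\ln s').
\]
The function $\zeta$ is even, and it is convex and decreases to $0$ on $[0,\infty)$. By P\'olya's criterion, it is the Fourier transform of a positive measure of mass $1/2$. So multiplication by $\zeta(\ln s_i-\ln s'_l)$ is an integral, against this measure, of left and right multiplications by diagonal unitary matrices. It therefore has norm at most $1/2$. The indicator factors are handled by triangular truncation.
\end{proof}

\subsection*{A deterministic estimate}
We first bound the combined effect of deleting each summand in turn.

\begin{lemma}\label{lem:delete}
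Let $Z_1,\dots,Z_W\succeq0$, $S=\sum_jZ_j$ and $D_j=S^{1/2}-(S-Z_j)^{1/2}$. Then
\[
\big\|[D_1\ \cdots\ D_W]\big\|_{2p}\le O(p)\Big(\sum_j\|Z_j\|_p^p\Big)^{1/(2p)} .
\]
\end{lemma}

\begin{proof}
All the matrices involved vanish on the kernel of $S$, so we may assume that $S\succ0$. Expanding the definition of $D_j$ gives
\[
S^{1/2}D_j+D_j(S-Z_j)^{1/2}=Z_j .
\]
Put $D=[D_1\ \cdots\ D_W]$ and $S'=\diag\big((S-Z_j)^{1/2}\big)_j$. Then the above identities read
\begin{equation}\label{eq:sylvester}
S^{1/2}D+DS'=S^{1/2}H,\qquad H:=V\diag\big(Z_j^{1/2}\big)_j,
\end{equation}
where $V=S^{-1/2}[Z_1^{1/2}\ \cdots\ Z_W^{1/2}]$. Since $VV^\top=I$, we have
\[
\|H\|_{2p}\le\big\|\diag(Z_j^{1/2})_j\big\|_{2p}=\Big(\sum_j\|Z_j\|_p^p\Big)^{1/(2p)} .
\]
Let $s_i>0$ and $s'_l\ge0$ be the eigenvalues of $S^{1/2}$ and $S'$. In the corresponding orthonormal eigenbases, \eqref{eq:sylvester} says that $D_{il}=\frac{s_i}{s_i+s'_l}H_{il}$. The claim now follows from Lemma \ref{lem:schur}.
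\end{proof}

\subsection*{Passing to the martingale}

\begin{proof}[Proof of Lemma \ref{lem:sqrt}]
Let $q=2p$, and let $\E_j$ be the conditional expectation given $Z_1,\dots,Z_j$. The matrix $(S-Z_j)^{1/2}$ is a function of the summands other than $Z_j$. By independence, $\E_j$ and $\E_{j-1}$ agree on it. With $D_j$ as in Lemma \ref{lem:delete}, we therefore have
\[
S^{1/2}-\E S^{1/2}=\sum_j(\E_j-\E_{j-1})S^{1/2}=\sum_j(\E_jD_j-\E_{j-1}D_j).
\]
The summands form a martingale difference sequence. We apply the Burkholder--Gundy inequality, then the triangle inequality, and then Stein's inequality for each of the filtrations $(\E_j)$ and $(\E_{j-1})$. This gives
\[
\big(\E\|S^{1/2}-\E S^{1/2}\|_q^q\big)^{1/q}\le Cq\,\big(\mathcal N(\E_jD_j)+\mathcal N(\E_{j-1}D_j)\big)\le2C^2q^2\,\mathcal N(D_j).
\]
By Lemma \ref{lem:delete}, $\mathcal N(D_j)\le O(p)\big(\sum_j\E\|Z_j\|_p^p\big)^{1/q}$. Raising to the power $q$ proves the lemma with $\kappa_p=O(p^6)$.
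\end{proof}

\section{Concluding remarks}

\subsection*{Summary}
For a fixed degree and a fixed accuracy, the sum-of-squares hierarchy is exponentially smaller than the list of all points of the cube \cite{SL}. We have shown that, for every semidefinite relaxation, the saving in the exponent must tend to zero as the degree grows. So in the limit of large degree, no relaxation has a better exponential rate than the hierarchy, or than enumeration.

\subsection*{The dependence on the arity}
For systems of $k$-ary constraints, Theorem \ref{thm:main} limits the saving to $O(k^{-1/8})$. A saving of order $1/k$ is achieved by a simple linear program, as follows.

Split the variables into $J>k$ nearly equal parts. Let $A(x)$ be the diagonal matrix that lists, for each part, the indicators of all assignments to the variables outside that part. Its size is at most $J\,2^{n-\lfloor n/J\rfloor}$. It represents every sum of nonnegative functions that each ignore some part.

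Let $f^j$ be the contribution to $f$ of the constraints that avoid the $j$-th part. Then $A$ represents $f^j-f^j_{\min}$. It also represents $f-f^j$, because every constraint avoids some part. Each constraint meets at most $k$ parts, so
\[
f_A\ge\frac1J\sum_jf^j_{\min}\ge f_{\min}-\frac kJ .
\]
The optimal saving for a small constant additive error is therefore $k^{-\Theta(1)}$. We have not tried to optimize the exponent $1/8$.

\subsection*{Limitations}
Our theorems concern relaxations whose feasible region is chosen before the truth tables of the constraints are known. They do not apply to general algorithms. They also leave aside the regime in which the degree is fixed and the error tends to zero. The obstacle there is that a random table has high degree, and the independence of its entries is exactly what Lemma \ref{lem:sqrt} uses.

\end{document}
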